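# Activated dynamics of a contact line on a disordered substrate

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the heat-bath dynamics of a two-dimensional Gaussian interface above a hard wall with strong i.i.d. pinning rewards. The substrate is a cylinder of circumference $L$ and length $N$. The interface is held at height $aN$ at one end, so that it meets the wall along a contact line. For $L\le N\le L^{11/10}$ we prove an Arrhenius law: up to an error $L^{2/3}(\log L)^{50}$, the logarithm of the mixing time is the depth of an explicit one-dimensional random potential. When $N/L$ exceeds a power of $\log L$, we deduce that $(LN)^{-1/3}\log T_{\rm mix}$ converges in law to a multiple of the depth of Brownian motion with parabolic drift. For $N=L(\log L)^{200}$ the mixing time is thus $\exp(L^{2/3+o(1)})$, in agreement with the scaling theory of contact lines.

## 1. Introduction

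A liquid that has reached the bottom of a cavity is not yet at equilibrium. Its contact line must still travel to the place where the contact angle takes the value given by Young's law. On a heterogeneous substrate the line gets trapped along the way. This paper determines, in a microscopic model, how long it takes to escape.

Lacoin and Teixeira [LT], following [DDH], studied a $(1+1)$-dimensional interface whose ends are held far above a homogeneous attractive wall. They computed the activation energy of the transition between the free and the pinned phase. They also proved that relaxation inside the pinned phase takes polynomial time. Related results are in [CMT, LY]. In these models the contact line reduces to isolated points and the substrate has no defects.

We work in the physical dimension $2+1$, with a random substrate. Our model is the Gaussian wetting model of [BDZ, CV]. See [GL] for a disordered version in higher dimension, and [BCF] for pinned Gaussian fields with elevated boundary conditions.

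The expected picture is the following. Displacing a piece of the contact line by $h$ costs an energy of order $h^2$, whatever the length of the piece [JdG]. For a piece of length $L$, the disorder in the swept region contributes $\sqrt{Lh}$. The two terms balance when $h=L^{1/3}$, at energy $L^{2/3}$ [dG, RJ, HM]. If barriers scale like energies, the line should relax in time $\exp(L^{2/3})$.

We prove this on slightly elongated substrates, and we identify the barrier and its limit law. Thus any amount of disorder makes the pinned phase itself metastable. We know of no earlier rigorous determination of this time scale. The contact line is not assumed to be a graph, and its elasticity is not linearized.

Two restrictions should be kept in mind. First, we assume strong pinning. Second, when $N$ and $L$ are comparable we obtain only the upper bound $T_{\rm mix}\le\exp(L^{2/3+o(1)})$.

The proof has three main ingredients.

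- **The line is thin.** We compare convexity of the free energy with its fluctuations, an idea used for ground states of elastic surfaces in [DEHP, DEP]. The exact shift symmetry of those models is absent here. We replace it by a sum rule that comes from monotonicity.
- **Two thin lines can be cut and reglued** at a cost equal, up to a logarithm, to the square of their width. Canonical paths with the encoding of [JS] then give a weak Poincaré inequality.
- **The dynamics is trapped between two chains with slowly varying parameters.** The use of monotonicity to pass from weak Poincaré inequalities to worst-case mixing appears in Ganguly and Gheissari [GG]. Our parameters are chosen so that no larger barrier is met on the way.

## 2. Model and results

### 2.1. Statics

Let $\mathbb T=\mathbb Z/L\mathbb Z$. Sites of $\mathbb T\times\mathbb Z$ are written $x=(x_1,x_2)$. Set $R_j=\mathbb T\times\{j\}$ (row $j$) and $\Lambda_n=R_1\cup\dots\cup R_{n-1}$. With $\phi=b$ on $R_0$ and $\phi=0$ on $R_n$, define
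$$
\pi_n^b(d\phi)=\frac1{Z_n^b}e^{-\mathcal H(\phi)}\prod_{x\in\Lambda_n}\big(\mathbf 1_{\phi_x>0}\,d\phi_x+e^{\omega_x}\delta_0(d\phi_x)\big),\qquad \mathcal H(\phi)=\frac12\sum_{\{x,z\}}(\phi_x-\phi_z)^2 .
$$
The sum runs over the edges that meet $\Lambda_n$. Under $\mathbb P$, the $\omega_x$ are i.i.d., bounded, non-constant, and at least $\omega_*$, a large absolute constant. Let $Z_n^{\rm G}=\int_{\mathbb R^{\Lambda_n}}e^{-\mathcal H}$, with zero boundary condition.

**Proposition 2.1.** *The following limits, as $L,n\to\infty$, exist and are positive:*
$$
F=\lim\frac1{Ln}\mathbb E\log\frac{Z_n^0}{Z_n^{\rm G}},\qquad \sigma^2=\lim\frac1{Ln}\operatorname{Var}\log Z_n^0 .
$$

In all the theorems we fix $a\in(0,\sqrt{2F})$, let $L\to\infty$, and assume
$$
L\le N\le L^{11/10},\qquad b=aN,\qquad \pi=\pi_N^b .
$$
A quantity is *negligible* if it is $O(L^{-p})$ for every $p$. An event holds *with overwhelming probability* (w.o.p.) if its complement has negligible probability.

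A site is *pinned* if $\phi_x=0$. Let $U$ be the set of unpinned sites of $\Lambda_N$, and let $\mathcal D$ be the union of the components of $U$ that meet $R_1$. The contact line is the boundary of $\mathcal D$. It lies between the rows
$$
Y^-=\min\{j\ge1: R_j\not\subset\mathcal D\},\qquad Y^+=\min\{j\ge1:R_j\cap\mathcal D=\emptyset\}.
$$
A line located at row $y$ pays the elastic energy of a wedge and loses the pinning free energy of $\Lambda_y$. This suggests the potential
$$
V(y)=\frac{Lb^2}{2y}+\log\frac{Z_y^0}{Z_y^{\rm G}} .
$$

**Theorem 2.2.** *With overwhelming probability under the joint law of $\omega$ and $\phi\sim\pi$,*
$$
Y^+-Y^-\le L^{1/3}(\log L)^{21},\qquad V(Y^-)\le\min_{[1,N]}V+L^{2/3}(\log L)^{50}.
$$

### 2.2. Dynamics

Each height is resampled at rate one from its conditional law given the other heights. We write $P_T$ for the semigroup and $\mathcal E(f)=\sum_x\pi(\operatorname{Var}_xf)$ for the Dirichlet form. Since heights are unbounded, we restrict the initial state and set
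$$
T_{\rm mix}=\inf\Big\{T:\ \sup_{0\le\phi\le2b}\|P_T(\phi,\cdot)-\pi\|_{\rm TV}\le\tfrac14\Big\}.
$$

### 2.3. The main results

The *depth* of a function $f$ on an interval $I$ is
$$
\operatorname{dp}_I(f)=\sup_{y_1\le y_2\le y_3\text{ in }I}\big[f(y_2)-\max(f(y_1),f(y_3))\big].
$$
The activation energy is the random variable $E=\operatorname{dp}_{[1,N]}(V)$.

**Theorem 2.3.** *With overwhelming $\mathbb P$-probability,*
$$
|\log T_{\rm mix}-E|\le L^{2/3}(\log L)^{50}.
$$

Let $B$ be a two-sided standard Brownian motion and $\mathcal W(s)=s^2+B_s$. The depth $\Xi=\operatorname{dp}_{\mathbb R}(\mathcal W)$ is almost surely positive and finite.

**Theorem 2.4.** *The variable $(LN)^{-1/3}E$ converges in law to $(2a\sigma^4)^{1/3}(2F)^{-1/2}\,\Xi$. If moreover $N\ge L(\log L)^{200}$, then*
$$
\frac{\log T_{\rm mix}}{(LN)^{1/3}}\Longrightarrow\frac{(2a\sigma^4)^{1/3}}{\sqrt{2F}}\,\Xi,
\qquad
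\frac{Y^\pm-aN/\sqrt{2F}}{(N^2/L)^{1/3}}\Longrightarrow\frac{(2a\sigma)^{2/3}}{2F}\operatorname{argmin}\mathcal W .
$$
*The first convergence is under $\mathbb P$, the second under the joint law.*

## 3. Technical preliminaries

Throughout, $L$ is large and
$$
\ell=\log L,\quad \xi=L^{1/3},\quad\rho=L^{1/9},\quad M=\lfloor L^{10/9}\rfloor,\quad W=\lceil\xi\ell^{20}\rceil,\quad\mathcal R=\xi^2\ell^{47}.
$$
All cylinders have length $O(M)$. Constants $c,C$ depend only on $a$ and on the range of $\omega$. We write $Z_n^b(\mathcal A)=Z_n^b\,\pi_n^b(\mathcal A)$. We use union bounds over polynomially many events without comment. By Markov's inequality, a jointly negligible event has negligible conditional probability given $\omega$, w.o.p.

### 3.1. Monotonicity and Gaussian bounds

Given the sum $\Sigma$ of its neighbors, a height has law proportional to $e^{-2s^2+s\Sigma}(\mathbf 1_{s>0}ds+e^{\omega_x}\delta_0)$. This law is stochastically increasing in $\Sigma$ and decreasing in $\omega_x$. Heat-bath chains can therefore be coupled monotonically. It follows that the Gibbs measure increases with the boundary data, with linear external fields and with the length of the cylinder, and that it decreases with $\omega$. Imposing the wall at a site without pinning also raises the field. The variables $U,\mathcal D,Y^\pm$ are increasing in $\phi$.

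A Gaussian free field on a subset of $\Lambda_n$ has variances at most $C(\ell+n/L)\le C\rho$. Suppose that its boundary data are nonnegative, with harmonic extension $u$, and condition it to be positive. Then
$$
P\big(\max|\phi-u|>s\big)\le e^{-cs^2/\rho},\qquad s\ge2\rho. \tag{3.1}
$$
The lower deviation is bounded by removing the conditioning. For the upper deviation, raise the boundary data by $\rho$; the conditioning event then has probability at least $1/2$.

Apply (3.1) conditionally on $U$ and use the maximum principle. Under $\pi_n^b$, w.o.p. and uniformly in $\omega$, we get
$$
b(1-x_2/Y^-)-2\rho\le\phi_x\le b(1-x_2/Y^+)_++2\rho\quad\text{for all }x. \tag{3.2}
$$

We use two further facts about free fields. Conditional variances are at least $1/4$, so all joint and conditional densities are at most one. If the mean is nonnegative, the FKG inequality shows that the field is positive on a set $K$ with probability at least $2^{-|K|}$.

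### 3.2. The pinned region

For $A\subset\Lambda_n$, let $Z_A^{+,b}$ be the integral of $e^{-\mathcal H}$ over fields that are positive on $A$ and zero on $\Lambda_n\setminus A$. Keeping only the edge above each site of $A$ gives $Z_A^{+,b}\le(2\pi)^{|A|/2}$. The same bound holds for any boundary data.

With zero boundary condition, the components of $U$ form a gas of non-adjacent polymers with weights
$$
\zeta(A)=Z_A^{+,0}e^{-\sum_{x\in A}\omega_x}.
$$
If $\operatorname{Re}\omega\ge\omega_*-2$, then $|\zeta(A)|\le\delta^{2|A|}$, where $\delta$ is small when $\omega_*$ is large. The Kotecký–Preiss theorem [KP] and Cauchy's estimate give the following expansion of the zero-boundary partition function of any finite set $\Lambda$:
$$
\log Z^0_\Lambda=\sum_{x\in\Lambda}\omega_x+\sum_{\Gamma\subset\Lambda}\psi(\Gamma),\qquad
\sum_{\Gamma\ni x}e^{|\Gamma|}\big(\|\psi(\Gamma)\|_\infty+\|\partial_{\omega_x}\psi(\Gamma)\|_\infty\big)\le\frac12 . \tag{3.3}
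$$
Here $\Gamma$ runs over connected sets, $\psi(\Gamma)$ is a translation-covariant function of $\omega|_\Gamma$, and the norms are suprema over $\omega\ge\omega_*-1$. In particular,
$$
\partial_{\omega_x}\log Z_\Lambda^0=e^{\omega_x}\frac{Z^0_{\Lambda\setminus\{x\}}}{Z^0_\Lambda}=\exp\Big(-\sum_{x\in\Gamma\subset\Lambda}\psi(\Gamma)\Big)\in[\tfrac12,1]. \tag{3.4}
$$

Let $\bar D$ be the set of sites of $\Lambda_n$ within distance one of $D\cup R_0$. Then
$$
\frac{Z_n^b(\mathcal D=D)}{Z_n^0}=Z_D^{+,b}\exp\Big(-\sum_{x\in D}\omega_x-\sum_{\Gamma\subset\Lambda_n,\ \Gamma\cap\bar D\ne\emptyset}\psi(\Gamma)\Big). \tag{3.5}
$$

**Lemma 3.1.**

(i) *Suppose that $Y^+\le y$ w.o.p. Raising $\omega$ on rows $\ge y+\rho$, or shortening the cylinder to any length $\ge y+\rho$, changes the law of $\mathcal D$ by a negligible amount.*

(ii) *Take two independent fields. Conditionally on any values of $\mathcal D,\mathcal D'$, w.o.p. all components of $(U\setminus\mathcal D)\cup(U'\setminus\mathcal D')$ have at most $\rho$ sites.*

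*Proof.* (i) The bound on $Y^+$ persists by monotonicity. For $D\subset\Lambda_y$, the exponent in (3.5) changes by at most $L^3e^{-\rho}$.

(ii) Given $\mathcal D$, a prescribed family of polymers is present with probability at most $\prod\zeta$. Hence, for any set $K$,
$$
\pi(K\subset U\setminus\mathcal D\mid\mathcal D)\le\delta^{|K|}\prod_{x\in K}\Big(1+\sum_{A\ni x}\delta^{|A|}\Big)\le(2\delta)^{|K|}.
$$
The two fields together cover $K$ with probability at most $(4\delta)^{|K|}$. Sum over connected sets of size $\lceil\rho\rceil$. ∎

### 3.3. Proof of Proposition 2.1 and estimates on the potential

Set $\eta_x=\omega_x+\sum_{\Gamma\ni x}\psi(\Gamma)/|\Gamma|$. This field is stationary, its covariances decay exponentially, and it differs from its planar version by $O(e^{-L})$. By (3.3), $\log Z_n^0-\sum_{\Lambda_n}\eta_x$ is $O(L)$. Its derivatives decay exponentially away from the two ends of the cylinder, so its variance is $O(L)$ by the Efron–Stein inequality.

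Together with (A.2), this proves that both limits exist, and that $\sigma^2=\sum_{x\in\mathbb Z^2}\operatorname{Cov}(\eta_0,\eta_x)$. We have $F\ge\omega_*-\frac12-\frac12\log2\pi>0$. By (3.4),
$$
\operatorname{Var}\log Z_n^0\ge\sum_x\operatorname{Var}\mathbb E[\log Z_n^0\mid\omega_x]\ge\tfrac14|\Lambda_n|\operatorname{Var}\omega_0,
$$
so $\sigma>0$. ∎

Let $S_y=\log Z_y^0-\mathbb E\log Z_y^0$. The same formulas give a number $\alpha=\sqrt{2F}+O(1/L)$ such that, for every $b$,
$$
V(y)=c_L+\alpha Lb+\frac{L(b-\alpha y)^2}{2y}+S_y+O(\ell+L/y). \tag{3.6}
$$

We use the bounded differences inequality [McD]: if the $i$-th of a family of independent variables can change $f$ by at most $c_i$, then $\mathbb P(|f-\mathbb Ef|\ge s)\le2\exp(-2s^2/\sum c_i^2)$. By (3.3), $S_y-S_{y'}$ is therefore sub-Gaussian with variance proxy $CL|y-y'|$. So w.o.p., for all $y,y'\le M$,
$$
|S_y-S_{y'}|\le\ell\sqrt{L|y-y'|}\le\tfrac\xi4|y-y'|+\ell^2\xi^2. \tag{3.7}
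$$

Call $f$ *almost increasing* on an interval if $f(y)\le f(y')+C\ell^2\xi^2$ whenever $y\le y'$. Define *almost decreasing* symmetrically. If $f$ is almost increasing to the right of $z$, discarding the points beyond $z$ lowers its depth by at most $C\ell^2\xi^2$. Indeed, either $y_2\ge z$, or $y_3$ can be replaced by $\min(y_3,z)$.

The fraction in (3.6) has derivative $\frac L2(\alpha^2-b^2/y^2)$. This equals $\mp\xi/4$ at $y=b/\alpha_\pm$, where
$$
\alpha_\pm=(\alpha^2\pm\xi^{-2}/2)^{1/2}.
$$
Let $b=aN$. The increments of $\log(Z_y^0/Z^{\rm G}_y)$ are $O(L)$, so $V$ is decreasing on $[1,cN]$. By (3.6) and (3.7), $V$ is almost decreasing to the left of $I_0=[b/\alpha_+,b/\alpha_-]$ and almost increasing to its right. Hence w.o.p.
$$
E=\operatorname{dp}_{I_0}(V)+O(\ell^2\xi^2),\qquad\min V=\min_{I_0}V+O(\ell^2\xi^2),\qquad|I_0|\le CN\xi^{-2}. \tag{3.8}
$$

## 4. Proof of Theorem 2.2

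In this section the height $b$ is a free parameter.

### 4.1. A priori bounds on the slope

**Lemma 4.1.** *There is $c_0\in(0,1)$ such that the following holds uniformly in $\omega$, for $L^{1/8}\le b\le2L\ell^5$ and $b\sqrt\ell\le n\le M$.*

(i) $\pi_n^b(Y^-\le b/\ell)\le e^{-cb^2/\rho}$.

(ii) *W.o.p. under $\pi_n^b$, we have $\phi_x\le b-c_0x_2+2\rho$ whenever $x_2\le b$.*

*Proof.* (i) Let $m=\lfloor b/\ell\rfloor$ and $x_2\le m$. Let $K$ be the part of $\Lambda_{2m}$ within lateral distance $2m$ of $x$. Pinning all sites outside $K$ makes $\{\phi_x=0\}$ more likely. The free field on $K$ then has mean at least $cb$ at $x$, and variance $v\le C(\ell+m/L)$ there. Sum over the pinned subsets of $K$ that contain $x$, and use the two facts at the end of Section 3.1. This gives
$$
\pi_n^b(\phi_x=0)\le C^{|K|}e^{-cb^2/v}.
$$
Since $|K|\le Cm\min(m,L)$, we have $|K|v\le Cm^2\ell\le Cb^2/\ell$, and (i) follows.

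(ii) Let $m=\lceil\kappa b\rceil$, with $\kappa$ a large constant. Let $K\ni x$ consist of rows $1,\dots,m$ and of $\min(m,L)$ consecutive columns. We claim that w.o.p. at least half of $K$ is pinned. By (3.2) and monotonicity, we may impose the boundary condition $2b$ on $K$.

Let $\phi^0=(2b-\operatorname{dist}(\cdot,K^c))_+$. Its support in $K$ has at most $C|K|/\kappa$ sites. Consider the fields that lie in $(\phi^0,\phi^0+1)$ on this support and vanish elsewhere. They show that the partition function is at least $\exp(\sum_K\omega-C|K|/\kappa)$. The configurations with at least $|K|/2$ unpinned sites have total weight at most $(2\delta)^{|K|}\exp(\sum_K\omega)$. The claim follows for large $\kappa$.

So at least $|K|/4$ pinned sites $z\in K$ have $z_2\ge m/4$. For each of them, the continuous-time walk killed on $R_0$ satisfies $p_{m^2}(x,z)\ge cx_2/(m|K|)$, by the one-dimensional estimates for its two coordinates. The walk from $x$ thus hits the pinned set before $R_0$ with probability at least $cx_2/m$. Apply (3.1) conditionally on $U$. ∎

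For $0\le r\le M/2$, let $\mu_r^b$ be the model between rows $r$ and $M$, with height $b$ on $R_r$. Write $\mu\lesssim\mu'$ if the two fields can be coupled so that w.o.p. $\phi\le\phi'$ on their common rows. Set $k(h)=\lceil3h/c_0\rceil$. In the range of Lemma 4.1, part (ii) and the Markov property give
$$
\mu_r^{b+h}\lesssim\mu_{r+k(h)}^b\qquad\text{if }h\ge\rho\text{ and }k(h)\le b, \tag{4.1}
$$
uniformly in $\omega$. Raising the boundary by $h$ thus has no more effect than moving it by $Ch$.

### 4.2. Concentration of the height

**Proposition 4.2.** *Let $\xi\ell^9\le b\le L\ell^5$, $d=\lfloor b/(10\ell)\rfloor$ and $x\in R_{r+d}$. Set $m_r(b)=\mathbb E\mu_r^b(\phi_x)$. Then $|\phi_x-m_r(b)|\le\xi\ell^7$ w.o.p. under $\mathbb P\otimes\mu_r^b$.*

*Proof.* We take $r=0$ to simplify the notation. Let $h=\xi\ell^5$ and $k=k(2h)\le d$.

*Step 1: a linear observable.* Define $\tilde\mu^b$ by removing the pinning on rows $\le4d$ and the wall on rows $<2d$. By Lemma 4.1(i) and (3.1), the distance $\|\tilde\mu^{b'}-\mu_0^{b'}\|_{\rm TV}$ is negligible for $|b'-b|\le h$, uniformly in $\omega$. Heights have polynomially bounded second moments, so their means also differ negligibly.

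Under $\tilde\mu^b$, the height $\phi_x$ equals $b/2+X$ plus a centered Gaussian of variance at most $C\rho$, where
$$
X=\sum_{z\in R_{2d}}p(z)\phi_z .
$$
Here $p$ is the exit distribution of the walk from $x$. It has mass $1/2$ on $R_{2d}$, and $p\le C(1/d+1/L)$ by (A.3).

By (A.1), the marginal of $\tilde\mu^b$ on rows $\ge2d$ depends on $b$ only through an external field $b/(2d)$ on $R_{2d}$. Moreover $\xi p\le h/(2d)$. So for $|\theta|\le\xi$, the tilt of this marginal by $e^{\theta X}$ lies stochastically between the marginals of $\tilde\mu^{b-h}$ and $\tilde\mu^{b+h}$.

*Step 2: two sum rules.* By (4.1), $\mu_0^{b+h}\lesssim\mu_k^{b-h}$. Lengthening the last cylinder by $k$ rows raises the field, and produces a translate of $\mu_0^{b-h}$ in a translated environment. We apply this comparison first to heights and then to contacts.

Let $m^\pm(j)$ be the mean height of row $j$ under $\mathbb P\otimes\tilde\mu^{b\pm h}$. The function $m^-$ is affine and nonnegative on $[0,2d]$, with $m^-(0)\le b$. Therefore
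$$
m^+(2d)\le m^-(2d-k)+1\le m^-(2d)+Ck\ell. \tag{4.2}
$$

Next let $(\omega_z,\Delta_z)_z$ be any i.i.d. family with $\Delta_z\ge0$ and $\omega_z$ in the same bounded range. For $z\in R_j$, put $q^\pm(j)=\mathbb E[\Delta_z\,\tilde\mu^{b\pm h}(\phi_z=0)]$. The comparison gives $q^+(j+k)\ge q^-(j)$ for $j<M-k$, up to a negligible multiple of $\mathbb E\Delta_0$. The sum over $j$ telescopes, and we obtain
$$
\mathbb E\sum_z\Delta_z\big[\tilde\mu^{b-h}(\phi_z=0)-\tilde\mu^{b+h}(\phi_z=0)\big]\le2kL\,\mathbb E\Delta_0. \tag{4.3}
$$

*Step 3: fluctuations of the free energy.* Let $G(\omega)=\mp\log\tilde\mu^b(e^{\pm\xi X})$. By Step 1, $\partial_{\omega_z}G$ lies between $0$ and the bracket in (4.3). In particular it lies in $[0,1]$.

Let $\nu$ be the law of $\omega_0$, and let $\nu_s\propto e^{s\omega}\nu$. For a function $g$ of one variable with $0\le g'\le1$, and any $s\in\mathbb R$,
$$
\log\nu(e^{sg})\le s\,\frac{\nu(ge^{sg})}{\nu(e^{sg})}\le s\,\nu_s(g).
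$$
The first inequality is the positivity of relative entropy. The second holds because $g$ and $\omega-g$ are both nondecreasing. Apply this to one coordinate at a time. We get $\log\mathbb Ee^{sG}\le s\,\mathbb E_sG$, where $\mathbb E_s$ refers to the product of the $\nu_s$.

Couple $\omega_z\sim\nu$ and $\omega'_z\sim\nu_s$ monotonically, and let $\Delta_z=|\omega'_z-\omega_z|$. Then $\mathbb E\Delta_0\le C|s|$. Integrating (4.3) along the segment from $\omega$ to $\omega'$ gives $|\mathbb E_sG-\mathbb EG|\le CkL|s|$. Thus $G$ is sub-Gaussian with proxy $CkL$. Since $L=\xi^3\le\xi^2k$, w.o.p.
$$
|G-\mathbb EG|\le\ell\sqrt{kL}\le\xi k\ell .
$$

*Step 4: conclusion.* Let $\bar X=\mathbb E\tilde\mu^b(X)$. By Step 1 and (4.2), the averaged mean of $X$ under each tilt $|\theta|\le\xi$ is within $Ck\ell$ of $\bar X$. Integrate in $\theta$ and use Step 3. W.o.p.,
$$
\log\tilde\mu^b\big(e^{\pm\xi(X-\bar X)}\big)\le C\xi k\ell.
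$$
Chernoff's bound gives $|X-\bar X|\le Ck\ell\le C\xi\ell^6$ w.o.p. ∎

### 4.3. Descent to the wall

Let $\mathcal T_{y,w}=\{y\le Y^-\le Y^+\le y+w\}$.

**Proposition 4.3.** *Let $b_0=L\ell^5$ and $w_0=\lceil\xi\ell^{10}\rceil$. There is a deterministic $y_*\in[b_0/(40\ell),Cb_0]$ such that $\mathcal T_{y_*,w_0}$ holds w.o.p. under $\mathbb P\otimes\mu_0^{b_0}$.*

*Proof.* Put $r_0=0$ and
$$
d_i=\lfloor b_i/(10\ell)\rfloor,\qquad r_{i+1}=r_i+d_i,\qquad b_{i+1}=m_{r_i}(b_i).
$$
Stop at the first index $n$ with $b_n<\xi\ell^9$. Lemma 4.1 and (3.2) give $b_i/2\le b_{i+1}\le b_i-c_0d_i/2$. Hence $n\le C\ell^2$ and $r_n\le Cb_0$. Let $k=k(\xi\ell^7)$, so that $k\le d_i/2$ for $i<n$ and $nk\le C\xi\ell^9$. Set $y_*=r_n-nk$.

The function $r\mapsto m_r(b)$ is nonincreasing, because the cylinder gets shorter. Proposition 4.2 and (4.1) therefore give
$$
\begin{aligned}
\mu_r^{b_i}&\lesssim\mu_{r+d_i}^{b_{i+1}+\xi\ell^7}\lesssim\mu_{r+d_i+k}^{b_{i+1}}&&\text{if }r\ge r_i,\\
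\mu_r^{b_i}&\gtrsim\mu_{r+d_i}^{b_{i+1}-\xi\ell^7}\gtrsim\mu_{r+d_i-k}^{b_{i+1}}&&\text{if }r\le r_i.
\end{aligned}
$$
By backward induction on $i$, w.o.p. the measure $\mu^{b_i}_{r_i-ik}$ has no pinned site up to row $y_*$. Indeed, its first $d_i$ rows are covered by Lemma 4.1(i), and the others by the second line above. Thus $Y^-\ge y_*$.

The first line gives $\mu_0^{b_0}\lesssim\mu_{r_n+nk}^{b_n}$. By Lemma 4.1(ii), $\mu_r^b\lesssim\mu_{r+\lfloor b\rfloor}^{(1-c_0/2)b}$ as long as $b\ge L^{1/8}$. Iterating, we find $r'\le r_n+C\xi\ell^9$ such that w.o.p. $\phi\le\beta:=2L^{1/8}$ on all rows $\ge r'$.

It remains to exclude long tentacles of $\mathcal D$. For $j\ge r'$, let $s_j=|\mathcal D\cap R_j|$ and $v_j=|\mathcal D\cap\{x_2>j\}|$. For given sizes $s\ge1$ and $v$, there are at most $L^s2^{s+4v}$ choices for these two sets. When $\phi\le\beta$ on $R_j$, pinning the second set costs an energy at most $\beta^2s/2$. So each choice has probability at most $\delta^{2v}e^{\beta^2s/2}$ on that event, and the total is at most $e^{\beta^2s-v}$.

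Hence w.o.p. $v_j\le2\beta^2s_j=2\beta^2(v_{j-1}-v_j)$ for all $j\ge r'$. It follows that $v_j$ vanishes within $C\beta^2\ell\le\xi$ rows. ∎

### 4.4. The free energy of a thin line

**Lemma 4.4.** *Let $\xi\le w\le\sqrt L$ be an integer. There is a deterministic $\tau_w$ such that, w.o.p.,*
$$
\log\frac{Z_n^b(\mathcal T_{y,w})}{Z_n^0}=\tau_w-V(y)+O\big(\ell^5w^2+\ell^2Lw\,|b/y-\alpha|\big) \tag{4.4}
$$
*for all $y\ge L/\ell$, $y+2w\le n\le M$ and $\ell^{-2}\le b/y\le\ell^2$. On the same event, (4.4) holds with $Z$ and $V$ computed in any environment $\omega'\ge\omega_*-1$ such that $|\omega'-\omega|\le\xi^{-2}$ on rows $\le y+2w$.*

*Proof.* Let $\Lambda_y\subset D\subset\Lambda_{y+w}$. The *shape* of $D$ is the translate of $D\setminus\Lambda_y$ by $-y$. Put $s=b/y$ and $j=y-w$. Let $g$ be the field on $R_j$, and $\bar g$ its average.

In $Z_D^{+,b}$ we impose $g\le3\ell^2w$ and remove the wall on $\Lambda_j$. Each operation changes the integral by a factor $1+o(1)$. For the first, use (3.1). For the second, the modified field dominates the free field on $\Lambda_y$ that vanishes on $R_y$, whose mean on $\Lambda_j$ is at least $sw\gg\rho$.

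Now integrate over $\Lambda_j$ using (A.1). We have
$$
\frac{L(b-\bar g)^2}{2j}=\frac{Lb^2}{2y}+\frac{Ls^2w}2-Ls\bar g+O(\ell^5w^2),\qquad Q_j(g)=Q_\infty(g)+O(\ell^5w^2).
$$
Replacing $s$ by $\alpha$ in the two middle terms costs $O(\ell^2Lw|s-\alpha|)$. With (A.2), we obtain
$$
\log Z_D^{+,b}=\log Z_y^{\rm G}-\frac{Lb^2}{2y}+\Phi(D),
$$
up to the error in (4.4). The term $\Phi(D)$ is deterministic and depends on $(D,y,b)$ only through the shape of $D$.

Up to $o(1)$, the exponent in (3.5) equals $-\log Z_y^0-\Psi_y(D)$, where
$$
\Psi_y(D)=\sum_{x\in D\setminus\Lambda_y}\omega_x+\sum_{\Gamma\cap(\bar D\setminus\Lambda_y)\ne\emptyset}\psi(\Gamma).
$$
The law of $\log\sum_De^{\Phi(D)-\Psi_y(D)}$ does not depend on $y$. Let $\tau_w$ be its mean. Its derivative in $\omega_x$ is at most $2e^{-\operatorname{dist}(x_2,[y,y+w])}$ in absolute value. By bounded differences, it is w.o.p. within $\ell\sqrt{Lw}\le\ell w^2$ of $\tau_w$. Replacing $\omega$ by $\omega'$ changes it by $O(\xi^{-2}Lw)=O(w^2)$. ∎

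### 4.5. Young's law

**Proposition 4.5.** *For $\omega$ outside a negligible set, the following holds. Let $0\le b\le L\ell^4$, $b/\alpha+2W\le n\le M/2$ and $\|\omega'-\omega\|_\infty\le\xi^{-2}$. Then $|Y^\pm-b/\alpha|\le W$ w.o.p. under $\pi_n^b$ in the environment $\omega'$, uniformly in $(b,n,\omega')$.*

*Proof.* Apply (4.4) with height $b_0$ and width $w_0$, at $y_*$ and at $\lfloor b_0/\alpha\rfloor$. Let $u$ be the distance between these two rows. The first event has probability at least $1/2$, so (3.6) and (3.7) give
$$
c\ell^{-5}u^2\le\ell\sqrt{Lu}+C\ell^5w_0^2+C\ell^2w_0u .
$$
Thus $u\le C\xi\ell^{17}$. Under $\mu_0^{b_0}$ we then have $|Y^\pm-b_0/\alpha|\le\xi\ell^{18}$ w.o.p. By (3.2), we also have $|\phi_x-(b_0-\alpha x_2)_+|\le C\xi\ell^{18}$.

Given $b$, let $r_\pm=\lfloor(b_0-b)/\alpha\pm\xi\ell^{19}\rfloor$. Then $\mu_{r_-}^b\lesssim\mu_0^{b_0}$ and $r_-<Y^-$, which gives the upper bound on $Y^+$. If $b\ge2\alpha\xi\ell^{19}$, then $\mu_0^{b_0}\lesssim\mu_{r_+}^b$, which gives the lower bound on $Y^-$. For smaller $b$ this lower bound is trivial. Both bounds have error $O(\xi\ell^{19})$. Translate, and use Lemma 3.1(i) to adjust the length.

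The same argument applies to the i.i.d. environments $\omega\pm\xi^{-2}$. Their slopes are $\alpha+O(\xi^{-2})$, by (3.4). Monotonicity then covers all $\omega'$ and all real $b$ at once. ∎

Call $(b,n,\omega')$ *admissible* if

- $0\le b\le L^{11/10}\ell$ and $b/\alpha+\sqrt L\le n\le M/2$;
- $\omega-\xi^{-2}\le\omega'\le100\ell$;
- either $b=0$, or $\omega'\le\omega+\xi^{-2}$ on rows $\le b/\alpha+\sqrt L$.

Let $I(b)$ be the set of integers $y$ with $|y-b/\alpha|\le3W(1+b/L)$.

**Proposition 4.6.** *For $\omega$ outside a negligible set, and uniformly over admissible triples, w.o.p. $Y^+-Y^-\le4W$ and $Y^-\in I(b)$. If $b\le L\ell^4$, then w.o.p. $|Y^\pm-b/\alpha|\le W$.*

*Proof.* By monotonicity and Lemma 3.1(i), we may assume that $n=\lfloor M/2\rfloor$ and $\|\omega'-\omega\|_\infty\le\xi^{-2}$. By Proposition 4.5, we may assume that $b>L\ell^4$.

Let $m=\lceil L\ell^2\rceil$ and $\beta_\pm=\alpha(m\pm2W)$. Apply Proposition 4.5 beyond row $r$. W.o.p., for every $r\le n-2m$:

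1. if $\phi\ge\beta_+$ on $R_r$, no site in rows $r+1,\dots,r+m$ is pinned;
2. if $\phi\le\beta_-$ on $R_r$, then $Y^-<r+m$;
3. if $\phi\le\beta_++5\rho$ on $R_r$, then $Y^+\le r+m+4W$.

Monotonicity in $b$ gives $Y^-\ge2m$. Since $b/n\to0$, (3.2) shows that item 2 applies at $r=n-2m$. We may therefore take $r=Y^--m$.

Given $U$, the harmonic function in (3.1) is constant on $R_r$ up to $o(1)$, by (A.3). So $\phi$ oscillates by at most $5\rho$ on $R_r$. Items 1 and 2 force $\beta_--5\rho\le\phi\le\beta_++5\rho$ on that row. Item 3 then bounds the width. Finally, (3.2) gives $|b/Y^--\alpha|\le CW/m$, so that $Y^-\in I(b)$. ∎

For $b\ge aL$, $y\in I(b)$ and $w\in\{5W,7W\}$, the error in (4.4) is $O(\mathcal R)$. If also $b\le L\ell^4$ and $y=\lfloor b/\alpha\rfloor-W$, both events $\mathcal T_{y,w}$ have probability at least $1/2$. This shows that $\tau_{7W}=\tau_{5W}+O(\mathcal R)$. With (3.6) and (3.7), it also shows that
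$$
\log(Z_n^b/Z_n^0)=c'_L-\alpha Lb-S_{\lfloor b/\alpha\rfloor}+O(\mathcal R),\qquad aL\le b\le L\ell^4, \tag{4.5}
$$
whenever $(b,n,\omega)$ is admissible.

The events $\mathcal T_{y,5W}$ with $y\in I(b)$ cover all but a negligible part of the space. So, for every admissible triple with $b\ge aL$,
$$
\log\pi_n^b(\mathcal T_{y,w})=\min_{I(b)}V-V(y)+O(\mathcal R),\qquad y\in I(b),\quad w\in\{5W,7W\}. \tag{4.6}
$$
Theorem 2.2 follows from Proposition 4.6, (4.6) and (3.8). ∎

## 5. Dynamics

We now prove Theorem 2.3. Fix $\omega$ such that the estimates of Sections 3 and 4 hold for it and for its translates by up to $M$ rows.

### 5.1. Activation energy and lower bound on the mixing time

Here $b=aN$. Suppose first that $N\le L\ell^5$. The fraction in (3.6) is convex, so (3.7) and (3.8) give $E\le\mathcal R$, and there is nothing to prove. Assume from now on that $N>L\ell^5$, and set
$$
m=\lceil L\ell^2\rceil,\qquad r=\Big\lfloor\frac{b-L\ell^4/2}{\alpha}\Big\rfloor,\qquad\beta_0=b-\alpha r,\qquad J=\{\beta:|\beta-\beta_0|\le\ell WN/L\}.
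$$
The position of the line can jump under a single update. We follow instead the average height $X$ of row $r$. Define
$$
\mathcal G=\{\beta_0/4\le\phi\le2b\text{ on rows }1,\dots,r+m\}.
$$
Let $\mathcal G'$ be the same event with bounds $\beta_0/3$ and $3b/2$.

**Lemma 5.1.** *For $\beta\in J$,*
$$
\pi(\mathcal G,\ X\in d\beta)=\exp\big(c(\omega)-V(r+\lfloor\beta/\alpha\rfloor)+O(\mathcal R)\big)\,d\beta,\qquad\pi(\mathcal G'\mid\mathcal G,X=\beta)\ge1-e^{-L},
$$
*where $c(\omega)$ does not depend on $\beta$.*

*Proof.* On $\mathcal G$, the substrate plays no role in rows $\le r+m$. Let $g$ be the field on $R_{r+m}$. At first, impose the constraints of $\mathcal G$ only on $g$, and integrate freely over $\Lambda_{r+m}$. The row averages form a Gaussian random walk, independent of the other Fourier modes. By (A.1), the resulting density of $X$ is proportional to
$$
e^{-L(b-\beta)^2/2r}\int_{\beta_0/4\le g\le2b}Z_m^{\rm G}\,e^{-L(\beta-\bar g)^2/2m-Q_{r+m}(g)}\,\mathcal Z(g)\,dg, \tag{5.1}
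$$
where $\mathcal Z(g)$ is the weight of the rest of the system. In this integral, $Q_{r+m}(g)=Q_m(g)+o(1)$.

Consider the model between rows $r$ and $N$ with constant height $\beta$ on $R_r$. Call its partition function $\hat Z^\beta$. For $g\ge\beta_0/4$, the wall between rows $r$ and $r+m$ has a negligible effect. So the integrand in (5.1) is $1+o(1)$ times the weight, in this model, of observing $g$ with no pinned site before it.

By Lemma 4.1(i) and (3.1), with probability at least $1-e^{-2L}$ this model has no such pinned site and satisfies $\beta_0/2\le g\le b$. The integral is therefore $(1+o(1))\hat Z^\beta$, and the other values of $g$ contribute a fraction $O(e^{-2L})$. For $\beta_0/2\le g\le b$, the conditional mean of the Gaussian field given $(X,g)$ lies in $[\beta_0/2-1,b+1]$, by (A.3). Hence $\mathcal G'$ then holds with conditional probability at least $1-e^{-2L}$. This proves the second assertion, and shows that restoring the constraints of $\mathcal G$ changes (5.1) by a factor $1+o(1)$.

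Apply (4.5) to $\hat Z^\beta$. By (3.3), the translated process $S$ at $y\ge L$ equals $S_{r+y}$, up to a constant and $o(1)$. So minus the logarithm of the density equals, up to a constant,
$$
\frac{L(\beta-\beta_0)^2}{2r}+S_{r+\lfloor\beta/\alpha\rfloor}+O(\mathcal R).
$$
For $y=r+\beta/\alpha$ we have $b-\alpha y=\beta_0-\beta$. Replacing the denominator $r$ by $y$ costs $O(\ell^6W^2)=O(\mathcal R)$. Conclude with (3.6). ∎

Choose $y_1\le y_2\le y_3$ attaining $\operatorname{dp}_{I_0}(V)$. Split $J$ at $\alpha(y_2-r)$ into two intervals $J_\pm$, and let $\mathcal S_\pm=\mathcal G\cap\{X\in J_\pm\}$. By (3.6) and (3.7), the values of $V$ that correspond to the endpoints of $J$ exceed $\max_{I_0}V$. Lemma 5.1 and (3.8) give
$$
\pi\big(\mathcal S_\pm,\ \operatorname{dist}(X,\partial J_\pm)\le1\big)\le e^{-E+C\mathcal R}\,\pi(\mathcal S_\pm).
$$
Proposition 4.6 and (3.2) give $\pi(\mathcal S_+\cup\mathcal S_-)\ge1/2$. Also, $V$ oscillates by $o(L)$ on the relevant interval. Hence $\pi(\mathcal S_\pm)\ge e^{-L}$ and $E=o(L)$.

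Consider updates from $\mathcal G$ that move a height in rows $\le r+m$ by more than $L$. In stationarity they occur at rate at most $e^{-cL^2}$. Any other update that leaves $\mathcal S_\pm$ starts outside $\mathcal G'$, or starts with $X$ within distance one of $\partial J_\pm$. The stationary flow out of $\mathcal S_\pm$ is thus at most $e^{-E+C\mathcal R}\pi(\mathcal S_\pm)$.

Start the chain from $\pi(\cdot\mid\mathcal S_\pm)$. With probability $1-o(1)$, its initial state is below $2b$ and it stays in $\mathcal S_\pm$ up to time $e^{E-C'\mathcal R}$. One of the two sets has $\pi$-measure at most $1/2$. Therefore $\log T_{\rm mix}\ge E-C'\mathcal R$.

### 5.2. Cutting and regluing two contact lines

In this subsection and the next, $\pi$ is the measure of an admissible triple and $w=7W$. If $b\le L\ell^4$, we set $y=\max(1,\lfloor b/\alpha\rfloor-W)$. Otherwise $y$ is any point of $I(b)$. In both cases $b\le C(y+w)$, and $b\ge cy$ if $y>w$.

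Let $\Lambda_y\subset A,A'\subset\Lambda_{y+w}$, and let $\Pi$ be a set of consecutive columns. Let $K$ be the set of sites of $A\cup A'$ that lie in rows $\ge y-w$ and within lateral distance $w$ of a side of $\Pi$. Define
$$
\tilde A=(A'\cap\Pi)\cup(A\setminus\Pi)\cup K,\qquad\tilde A'=(A\cap\Pi)\cup(A'\setminus\Pi)\cup K. \tag{5.2}
$$

**Lemma 5.2.** $Z_A^{+,b}Z_{A'}^{+,b}\le e^{C\ell W^2}Z_{\tilde A}^{+,b}Z_{\tilde A'}^{+,b}$.

*Proof.* Let $O=\Lambda_{y-w}\cup K$. Define $Z^*_A$ like $Z_A^{+,b}$, except that heights in $O$ range over $\mathbb R$ and heights in $A\setminus O$ range over $(0,Cw]$.

We have $Z_A^{+,b}\le2Z_A^*$. Indeed, the upper constraint holds w.o.p. by (3.1). Releasing the pinned sites of $K$ increases the integral, because Gaussian densities are at most one.

We also have $Z_{\tilde A}^*\le2^{|K|+1}Z_{\tilde A}^{+,b}$. First impose positivity on $K$, which costs at most $2^{|K|}$. Then drop the upper constraint. The resulting field is positive on $\Lambda_{y-w}$ w.o.p., as in the proof of Lemma 4.4.

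Since $|K|\le Cw^2$, it remains to compare the starred quantities. Integrate out $O$. Up to a constant factor common to all four, this leaves the energy $\frac12\sum_{\{x,z\}}c(x,z)(\phi_x-\phi_z)^2$. The $c(x,z)\ge0$ are the conductances of the network reduced to $O^c$.

Exchange $\phi$ and $\phi'$ in $\Pi$. This is a measure-preserving bijection between the two domains of integration. It changes the total energy by
$$
\sum_{x\in\Pi,\ z\notin\Pi}c(x,z)(\phi_x-\phi'_x)(\phi_z-\phi'_z).
$$
Only sites of $(A\cup A')\setminus O$ contribute, and $|\phi-\phi'|\le Cw$ there. By the Dirichlet principle, the sum of the contributing conductances is at most $2\mathcal H(f)$, for any $f$ equal to $\mathbf 1_\Pi$ on that set.

Let $f_0$ be the lateral moving average of $\mathbf 1_\Pi$ with radius $w-1$. Put $f=f_0$ on rows $y-w,\dots,y+w$, which costs energy $O(1)$. On each side, use the bounded harmonic extension. Since $|\hat f_0(q)|^2\le C/(Lq^2)$, it costs at most $C\sum_{q\ne0}|q||\hat f_0(q)|^2\le C\ell$. ∎

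### 5.3. Decomposition of the chain and a weak Poincaré inequality

Let $\nu$ now denote the law of $U$, and set $\bar f(U)=\pi(f\mid U)$. Then
$$
\operatorname{Var}_\pi f=\nu[\operatorname{Var}_\pi(f\mid U)]+\operatorname{Var}_\nu\bar f .
$$

For the first term we use [Wu, Theorem 2.1]. It concerns a measure with finite second moments whose conditional law at $x$ is $c_{xz}$-Lipschitz in the spin at $z$, for the Wasserstein distance $W_1$. It states that the heat-bath spectral gap is at least one minus the spectral radius of $(c_{xz})$.

Given $U$, the conditional law of a height is a truncated Gaussian. It is stochastically increasing in $\Sigma$, and the derivative of its mean is its variance, which is at most $1/4$. So $c_{xz}\le\frac14\mathbf 1_{x\sim z}$, and the spectral radius is at most $1-c/M^2$. Consequently
$$
\nu[\operatorname{Var}_\pi(f\mid U)]\le CM^2\mathcal E(f). \tag{5.3}
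$$

Given the other heights, the probability $p$ that $x$ is pinned satisfies $p\le CL^{100}(1-p)$. We deduce that
$$
\nu(A)\le CL^{100}\nu(A\cup\{x\}),\qquad\sum_{A}\sum_{x\notin A}\nu(A)\big(\bar f(A)-\bar f(A\cup\{x\})\big)^2\le L^C\mathcal E(f). \tag{5.4}
$$
To see the second bound, condition on the heights off $x$. Let $f_0$ be the value of $f$ at $\phi_x=0$, and $f_1$ its mean given $\phi_x>0$. By Jensen's inequality, the summand is at most
$$
2\pi\Big[\mathbf 1_{U\setminus\{x\}=A}\ p\,\big((f_0-f_1)^2+(f_1-\bar f(A\cup\{x\}))^2\big)\Big].
$$
The first part is controlled by $\operatorname{Var}_xf\ge p(1-p)(f_0-f_1)^2$. The second is at most $CL^{100}\nu(A\cup\{x\})\operatorname{Var}_\pi(f\mid U=A\cup\{x\})$, and (5.3) applies.

Call a pair $(U,U')$ *good* if both sets belong to $\mathcal T_{y,6W}$ and the conclusion of Lemma 3.1(ii) holds.

**Lemma 5.3.** *We have*
$$
\sum_{(U,U')\text{ good}}\nu(U)\nu(U')\big(\bar f(U)-\bar f(U')\big)^2\le e^{\mathcal R}\,\pi(\mathcal T_{y,7W})\,\mathcal E(f).
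$$

*Proof.* For a good pair, the components of $U\cup U'$ that meet $R_1$ lie in $\Lambda_{y+7W}$. Let $A,A'$ be the parts of $U,U'$ in these components. The other components have at most $\rho$ sites each.

We pass from $(U,U')$ to $(U',U)$ through pairs $(U_i,U_i')$. First exchange the two sets on the small components, one component at a time, in lexicographic order. Then apply (5.2) to $A,A'$, with $\Pi$ growing one column at a time. When $\Pi$ is empty or full, we take $K=\emptyset$.

The weights factorize over the components of $U\cup U'$, and the pinning rewards change only on $K$. By Lemma 5.2,
$$
\nu(U)\nu(U')\le e^{C\ell W^2}\nu(U_i)\nu(U_i').
$$
Moreover $U_i\cup U'_i=U\cup U'$, $U_i'\in\mathcal T_{y,7W}$ and $|U_i\triangle U_{i+1}|\le CW^2$.

Join $U_i$ to $U_{i+1}$ by adding sites one at a time up to $U_i\cup U_{i+1}$, and then removing sites. The whole path has at most $L^5$ steps. Each step joins a set $\hat U$ to $\hat U\cup\{x\}$, where $\hat U$ is some $U_i$ with at most $CW^2$ sites added. By the first bound in (5.4),
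$$
\nu(U)\nu(U')\le e^{C\ell W^2}\nu(\hat U)\nu(U_i').
$$
The pair $(U,U')$ is determined by $(\hat U,U_i')$, the index $i$, the set $\hat U\setminus U_i$ and the restrictions of $U,U'$ to $K$. These extra data take at most $e^{C\ell W^2}$ values.

Apply Cauchy–Schwarz along the path, sum over $U_i'\in\mathcal T_{y,7W}$, and use the second bound in (5.4). ∎

Let $E'$ be the depth on $I(b)$ of the potential of the admissible triple if $b>L\ell^4$. Let $E'=0$ otherwise.

**Proposition 5.4.** *There is a negligible $\varepsilon$ such that, for every admissible triple and every bounded $f$,*
$$
\operatorname{Var}_\pi f\le e^{E'+C\mathcal R}\,\mathcal E(f)+\varepsilon\|f\|_\infty^2 .
$$

*Proof.* By (5.3), it suffices to bound $\operatorname{Var}_\nu\bar f$. If $b\le L\ell^4$, two independent samples form a good pair w.o.p., and Lemma 5.3 concludes.

Otherwise let $p_y=\pi(\mathcal T_{y,5W})$. Take independent sets $U_y,U'_y$ with law $\nu(\cdot\mid\mathcal T_{y,5W})$, for $y\in I(b)$. By Lemma 3.1(ii), the pairs $(U_y,U_{y+1})$ and $(U_y',U_y)$ are good w.o.p. Lemma 5.3 and (4.6) give
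$$
\mathbf E\big(\bar f(U_y)-\bar f(U_{y+1})\big)^2\le e^{C\mathcal R}p_{y+1}^{-1}\,\mathcal E(f)+\varepsilon\|f\|_\infty^2 .
$$
The same bound holds for $(U'_y,U_y)$, with $p_y$ in place of $p_{y+1}$. By Proposition 4.6,
$$
\operatorname{Var}_\nu\bar f\le\sum_{y_1\le y_3}p_{y_1}p_{y_3}\,\mathbf E\big(\bar f(U'_{y_1})-\bar f(U_{y_3})\big)^2+\varepsilon\|f\|_\infty^2 .
$$
Telescope through the intermediate rows $y_2$. By (4.6),
$$
\frac{p_{y_1}p_{y_3}}{p_{y_2}}\le\frac{\min(p_{y_1},p_{y_3})}{p_{y_2}}\le e^{E'+C\mathcal R}.
$$
Polynomial factors are absorbed in $\varepsilon$ and $e^{C\mathcal R}$. ∎

### 5.4. Upper bound on the mixing time

We return to $b=aN$ and $\pi=\pi_N^b$. Let $\chi(s)=\min(1,s_+)$. We define two monotone paths of admissible parameters $(b',\omega')$.

*The lower path* uses length $N$. Start with $b'=0$, and lower $\omega'$ from $100\ell$ to $\omega+\xi^{-2}$. Then let $z$ increase from $0$ to $N$, with
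$$
b'=\min(b,\alpha_+z),\qquad\omega'_x=\omega_x+\xi^{-2}\chi(x_2-z).
$$

*The upper path* uses length $5N$. Let $z$ decrease from $4N$ to $0$, with
$$
b'=\max(b,\alpha_-z),\qquad\omega'_x=\omega_x-\xi^{-2}\chi(z-x_2).
$$
Then raise $\omega'$ to $100\ell$ on rows $\ge N$.

**Lemma 5.5.** *Along both paths, $E'\le E+C\ell^2\xi^2$.*

*Proof.* Consider the lower path. To the left of $z$, the change of environment does not affect the potential. For $z\le y\le y'$, it increases the increment between $y$ and $y'$ by at least $\frac\xi2(y'-y)-C\xi$, by (3.3) and (3.4). In that region $b'/y\le\alpha_+$, so the fraction in (3.6) has slope at least $-\xi/4$. By (3.7), the potential is almost increasing to the right of $z$.

To the left of $z$ there are two cases. If $b'=b$, the potential equals $V$. If $b'=\alpha_+z$, the slope is at most $-\xi/4$, and the potential is almost decreasing. The depth is at most $E+C\ell^2\xi^2$ in both cases.

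The upper path is symmetric. The potential is almost decreasing to the left of $z$. To the right of $z$, it is either almost increasing, or equal to $V$ up to a constant and $O(\xi)$. The last stage does not affect the potential on $I(b)$. ∎

Discretize each path into $O(L^{12})$ steps, each changing the parameters by at most $L^{-10}$. Let $\pi_0,\pi_1,\dots$ be the corresponding measures. The event $\{\max\phi\le L^2\}$ holds w.o.p. under each of them, and on it $d\pi_{i-1}/d\pi_i\le2$.

Let $A_*=e^{E+C\mathcal R}$. By Proposition 5.4, Lemma 5.5 and Gronwall's lemma, the dynamics of $\pi_i$ satisfies
$$
\operatorname{Var}_{\pi_i}(P_Tf)\le e^{-2T/A_*}\operatorname{Var}_{\pi_i}f+\varepsilon\|f\|_\infty^2 .
$$
Apply this to $f=\min(2,d\pi_{i-1}/d\pi_i)$. In time $LA_*$, the dynamics carries $\pi_{i-1}$ to within negligible total variation distance of $\pi_i$. Start from $\pi_0$ and run these dynamics in succession. The two paths define two processes $\phi^-$ and $\phi^+$.

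A site with $\omega'_x=100\ell$ belongs to a polymer with probability at most $CL^{-100}$. For $b'=0$, this bounds its probability of being unpinned. So $\phi^-$ starts from zero with probability at least $1-L^{-90}$. For the same reason, the final state of $\phi^+$ is pinned on $R_N$ with that probability. The final laws of both processes on $\Lambda_N$ are therefore within $L^{-89}$ of $\pi$. By Proposition 4.6 and (3.2), $\phi^+$ starts above $2b$ on $\Lambda_N$ w.o.p.

Take a chain started from any state below $2b$, and a stationary chain. In the monotone coupling, both stay between $\phi^-$ and $\phi^+$ with probability at least $1-L^{-89}$. Compare the final expectations of $\sum_{x\in\Lambda_N}\min(\phi_x^\pm,L^2)$. Markov's inequality shows that, with probability $1-o(1)$, the two chains then differ by at most $L^{-40}$ at every site.

Run them for a further time $\ell^2$, coupling each update optimally. As long as the heights are at most $L^2$, an update fails to agree with probability at most $CL^{-38}$. With probability $1-o(1)$ the heights stay in this range, every site is updated, and there are at most $L^3$ updates. The two chains then coincide.

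Hence $\log T_{\rm mix}\le E+C\mathcal R$. Together with Section 5.1, this proves Theorem 2.3. ∎

## 6. Proof of Theorem 2.4

Let $y_0=b/\alpha$. Define $h$ and $\mathsf e$ by
$$
\mathsf e=\frac{L\alpha^2h^2}{2y_0}=\sigma\sqrt{Lh},
\qquad\text{so that}\qquad
h=\frac{(2a\sigma N)^{2/3}}{\alpha^2L^{1/3}},\quad\mathsf e=\frac{(2a\sigma^4LN)^{1/3}}{\alpha}.
$$
Interpolating linearly, set
$$
B^L_s=\frac{S_{y_0+hs}-S_{y_0}}{\mathsf e},\qquad\mathcal W^L(s)=\frac{V(y_0+hs)-V(y_0)}{\mathsf e}.
$$

By Section 3.3, the increments of $S$ are centered sums of the $\eta_x$, up to terms of variance $O(L)$. Restricting the definition of $\eta_x$ to $|\Gamma|\le k$ gives a bounded, finitely dependent field, to which the central limit theorem applies. By the Efron–Stein inequality, the remainder has variance at most $Ce^{-k}$ per site. So the finite-dimensional laws of $B^L$ converge to those of $B$.

The increments of $B^L$ are uniformly sub-Gaussian. By Kolmogorov's criterion and a union bound over $j\in\mathbb Z$, the $1/3$-Hölder constant of $B^L$ on $[j,j+1]$ is at most $\Theta_L(1+|j|)^{1/4}$, for a tight family $\Theta_L$. With (3.6), this shows that $\mathcal W^L\Rightarrow\mathcal W$ locally uniformly.

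We now control the tails. The region $y\le cN$, where $V$ is decreasing, plays no role. Elsewhere, the error in (3.6) is $o(\mathsf e)$, and the deterministic part of $\mathcal W^L$ has outward slope at least $c|s|$. For $|j|\ge C\Theta_L^{4/3}$, a full outward unit step therefore increases $\mathcal W^L$ by at least $c|j|$. Within one unit step, the outward drop is at most
$$
\max_{u\ge0}\big(C\Theta_L|j|^{1/4}u^{1/3}-c|j|u\big)+o(1)\le C\Theta_L^{3/2}|j|^{-1/8}+o(1).
$$
So restricting $\mathcal W^L$ to $[-j,j]$ changes its depth by an amount that tends to zero in probability, as $L\to\infty$ and then $j\to\infty$. The near-minimizers of $\mathcal W^L$ are tight as well.

The same bounds hold for $\mathcal W$, so $\Xi<\infty$. Also $\Xi>0$, because $\mathcal W$ is monotone on no interval. The depth on a compact interval is continuous for the uniform norm. Hence $E/\mathsf e\Rightarrow\Xi$.

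If $N\ge L\ell^{200}$, then $L^{2/3}\ell^{50}=o(\mathsf e)$ and $L^{1/3}\ell^{21}=o(h)$. Theorem 2.3 gives the limit of $\log T_{\rm mix}$. The minimizer of $\mathcal W$ is almost surely unique [KiP], so Theorem 2.2 gives $(Y^\pm-y_0)/h\Rightarrow\operatorname{argmin}\mathcal W$. Finally, $y_0-aN/\sqrt{2F}=O(N/L)=o(h)$. ∎

## Appendix A. The free field on a slab

For $q\in\frac{2\pi}L\mathbb Z\cap(-\pi,\pi]$, define $\gamma_q\ge0$ by $\cosh\gamma_q=2-\cos q$. Then $\gamma_q\asymp|q|$, and $\gamma$ is Lipschitz. The unitary Fourier transform in $x_1$ splits $\mathcal H$ into independent one-dimensional chains.

With data $b$ on $R_0$ and $g$ on $R_j$,
$$
\int_{\mathbb R^{\Lambda_j}}e^{-\mathcal H}=Z_j^{\rm G}\exp\Big(-\frac{L(b-\bar g)^2}{2j}-Q_j(g)\Big),\qquad
Q_j(g)=\frac12\sum_{q\ne0}\Big(1-\frac{\sinh(j-1)\gamma_q}{\sinh j\gamma_q}\Big)|\hat g(q)|^2. \tag{A.1}
$$
The coefficient exceeds its limit $1-e^{-\gamma_q}$ by $e^{-j\gamma_q}\sinh\gamma_q/\sinh j\gamma_q$. Hence
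$$
0\le Q_j(g)-Q_\infty(g)\le j^{-1}e^{-cj/L}\|g\|_2^2 .
$$

The chain of mode $q$ has determinant $\sinh j\gamma_q/\sinh\gamma_q$, read as $j$ when $q=0$. For $j\le M$ this gives
$$
\log Z_j^{\rm G}=Lf_Lj+c''_L+O(\ell+L/j),\qquad f_L=\frac12\log2\pi-\frac1{2L}\sum_q\gamma_q=f_\infty+O(1/L). \tag{A.2}
$$
For arbitrary $j$, the error is $O(\log j+L/j)$.

Finally, the harmonic function with data $0$ on $R_0$ and $g$ on $R_j$ has Fourier coefficients
$$
\hat g(q)\,\frac{\sinh i\gamma_q}{\sinh j\gamma_q}\quad\text{on row }i,\qquad\text{and}\qquad\frac{\sinh i\gamma_q}{\sinh j\gamma_q}\le e^{-(j-i)\gamma_q}. \tag{A.3}
$$
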